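\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cont}{cont}
\DeclareMathOperator{\Sing}{Sing}
\newcommand{\define}[1]{\textbf{#1}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title[Betti Numbers of Fixed Degree]{A Singly Exponential Bound on Betti Numbers of Fixed Degree under a Lower Curvature Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
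We prove that, for each fixed $k$, the $k$-th Betti number of a nonnegatively curved $n$-dimensional manifold grows at most exponentially in $n$, over any field. For $k\geq 2$ this improves the bounds of Gromov and Abresch, of which the better is $\exp(O(n^3))$. The result holds for Alexandrov spaces, where it settles the order of growth: for each $k\geq 3$ the largest possible $k$-th Betti number is $2^{\Theta(n)}$. The proof glues local bounds with a \v{C}ech complex and uses a Gaussian inequality to control the covers at all scales together. Our constant depends on $k$, so we do not obtain a singly exponential bound for the sum of all Betti numbers.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction and Main Results}\label{sec:intro}

A lower bound on sectional curvature limits the amount of homology that a space can carry.
Gromov \cite{gromov-betti} proved that the total Betti number of a closed $n$-manifold with curvature at least $-1$ and diameter at most $D$ is bounded in terms of $n$ and $D$.
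For nonnegative curvature he conjectured that the torus is extremal, so that the bound should be $2^n$.

The published estimates are far from this, even in their order of growth.
The best that we know of is Abresch's bound $\exp(O(n^3))$ \cite{abresch}.
For the first Betti number a bound $2^{O(n)}$ has been available since 1978 \cite{gromov-flat}, but its proof goes through the fundamental group.
We know of no singly exponential bound in the literature for $b_2$, or for any higher fixed degree.

In this paper we prove such a bound in every fixed degree.
We work with Alexandrov spaces, a class that contains the complete Riemannian manifolds with the corresponding lower bound on sectional curvature.
We write $b_i(X;\F)=\dim H_i(X;\F)$.

\begin{thm}[Singly Exponential Bound]\label{thm:main}
There is an absolute constant $C$ with the following property.
Let $X$ be an Alexandrov space of dimension $n\geq 2$, let $k\geq 0$, and let $\F$ be a field.
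\begin{enumerate}
\item If $X$ has nonnegative curvature, then
\[
\sum_{i=0}^k b_i(X;\F)\leq \exp\big(C(k+1)^{11}n\big).
\]
\item If $X$ has curvature at least $-1$ and diameter at most $D$, then
\[
\sum_{i=0}^k b_i(X;\F)\leq \exp\big(C(k+1)^{11}n+(n-1)D\big).
\]
\end{enumerate}
\end{thm}

No upper curvature bound or lower volume bound is assumed, and $X$ may be noncompact in (1).
Both parts follow from a local statement, Theorem \ref{thm:local}.
In nonnegative curvature the estimate improves on $\exp(O(n^3))$ whenever $k=o(n^{2/11})$.

For Alexandrov spaces exponential growth does occur, as simple quotients of products of spheres show (Proposition \ref{prop:examples}).
This determines the order of growth.

\begin{thm}[Order of Growth]\label{thm:growth}
Let $\beta_k(n;\F)$ be the supremum of $b_k(X;\F)$ over compact nonnegatively curved Alexandrov spaces of dimension $n$.
Suppose that $k\geq 3$, or that $k=2$ and $\F$ has positive characteristic. Then for all $n\geq k$,
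\[
2^{\lfloor (n-k)/2\rfloor}\leq \beta_k(n;\F)\leq \exp\big(C(k+1)^{11}n\big).
\]
In particular, $\beta_k(n;\F)=2^{\Theta(n)}$ for fixed $k$.
\end{thm}

These results do not prove Gromov's conjecture.
That conjecture concerns all degrees together, and for $k$ comparable to $n$ our bound is weaker than Abresch's.

\subsection{Prior Work on Betti Number Bounds}\label{sec:prior}

Gromov's proof \cite{gromov-betti} measures a ball by its \emph{content}, the rank of the map on homology into a larger concentric ball.
A Mayer--Vietoris argument bounds the content of a ball by the contents of the smaller balls in a cover.
Scales at which the distance function has no critical points can be skipped, and Toponogov's theorem limits the number of remaining scales.
Abresch \cite{abresch} sharpened the estimates and treated asymptotically nonnegative curvature.
Weiss \cite{weiss} replaced Betti numbers by the number of cells in a dominating complex.
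The examples of Sha and Yang \cite{sha-yang} show that a lower Ricci bound is not enough.

Extensions to Alexandrov spaces were given by Koh \cite{koh} and by Liu and Shen \cite{liu-shen}.
Yamaguchi \cite{yamaguchi} gave a proof through the theory of collapsing, in which the center of a ball is moved to a better position before rescaling.
Fujioka \cite{fujioka} carried that method over to extremal subsets.

Stopping Gromov's argument at degree $k$ does not give a singly exponential bound.
The number of scales that cannot be skipped may be proportional to $n$, as it is for a product of circles of very different lengths.
At each of them the argument pays for a cover with $2^{O(n)}$ members.
The resulting exponent is therefore quadratic in $n$, even for fixed $k$.

\subsection{Our Contribution to the Covering Method}

We keep Gromov's framework of contents and covers, and change both the sets that are covered and the way their cost is counted.
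\begin{enumerate}
\item We deform each ball into a subset that we call its \emph{core}, and we cover only the core. This is a local, finite-scale version of the totally convex sets of Cheeger and Gromoll \cite{cheeger-gromoll} and of Sharafutdinov's retraction \cite{sharafutdinov}.
\item At a fixed point, vectors pointing into cores of different scales have inner products that are negative or small. It follows that the metric entropies of these cores add up to $O(n)$ over \emph{all} scales (Proposition \ref{prop:budget}). The model for this step is the fact that the squared Gaussian widths of a convex cone in $\R^n$ and of its polar add up to at most $n$; see \cite{crpw}.
\item The centers of the balls move as the scale decreases, whereas (2) concerns one point. We deal with this by using balls of two sizes. A large ball is centered where the entropy has dropped by half. A small ball stays away from all such points, so its entropy can be charged to the limit of the centers (Proposition \ref{prop:step}).
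\end{enumerate}

\section{Background on Alexandrov Spaces, Gradient Flows and Gaussian Width}\label{sec:background}

This section states the published results on which the upper bound rests.
General references are \cite{bgp} and \cite{akp}.

\subsection{Comparison Geometry}

An \define{Alexandrov space} of curvature at least $\kappa$ is a complete length space of finite Hausdorff dimension that satisfies Toponogov's triangle comparison with the plane of curvature $\kappa$.
Closed bounded subsets of such a space are compact.
Until the end of Section \ref{sec:upper}, $X$ is an $n$-dimensional Alexandrov space of curvature at least $-1$.
We write $|xy|$ for distance and $B(x,r)$ for the open ball.

For $x,y\in X$ we fix a minimizing geodesic from $x$ to $y$, parametrized by $[0,1]$.
Its initial vector in the tangent cone $T_x$ is denoted by $\log_x y$ and has length $|xy|$.
A point $x$ is \define{regular} if $T_x$ is isometric to $\R^n$.
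We use the following facts.
\begin{enumerate}
\item[(A1)] Regular points are dense \cite{bgp}.
\item[(A2)] (Hinge comparison.) The distance $|yy'|$ is at most the third side of the hyperbolic triangle with sides $|xy|$ and $|xy'|$ and the same angle at $x$ \cite{bgp}.
\item[(A3)] (Bishop--Gromov.) The ratio $\operatorname{vol}B(x,t)/V(t)$ is nonincreasing in $t$, where $V(t)=\int_0^t\sinh^{n-1}s\,ds$ \cite{bgp}.
\item[(A4)] For each $z\in X$, the ball $B(z,s)$ is contractible for all sufficiently small $s>0$. This is due to Perelman \cite{perelman}; another proof is in \cite{mitsuishi-yamaguchi}.
\end{enumerate}

\subsection{Semiconcave Functions and their Flows}

A locally Lipschitz function $f$ on an open subset of $X$ is \define{$\lambda$-concave} if $f(\gamma(t))-\lambda t^2/2$ is concave along every unit speed geodesic $\gamma$ in that subset.\footnote{When $X$ has boundary, \cite{petrunin} asks for this on the double of $X$. Our functions are minima of constants and of squared distance functions plus constants, so they satisfy this condition as well.}
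A finite-valued infimum of uniformly Lipschitz $\lambda$-concave functions is $\lambda$-concave.
By comparison with the hyperbolic plane, the second derivative of $|q\,\cdot|^2$ at distance $d$ from $q$ is at most $2d\coth d$. Hence
\begin{equation}\label{eq:concave}
|q\,\cdot|^2 \text{ is $4$-concave on } B(q,3/2).
\end{equation}

The next theorem collects the basic properties of the gradient flow of Perelman and Petrunin.

\begin{thm}[{\cite[\S\S1.3, 2.1, 2.2]{petrunin}}]\label{thm:flow}
Let $f$ be $\lambda$-concave on an open set $\Omega\subset X$.
At each $y\in\Omega$ it has a gradient $\nabla_y f\in T_y$, which depends only on the germ of $f$ and vanishes at a maximum.
If the minimizing geodesics from $y$ to $x$ lie in $\Omega$, then
\begin{equation}\label{eq:gradient}
\langle \log_y x,\nabla_y f\rangle\geq f(x)-f(y)-\tfrac{\lambda}{2}|xy|^2 .
\end{equation}
Each point of $\Omega$ is the start of a unique curve $\alpha$ with right derivative $\alpha^+(t)=\nabla_{\alpha(t)}f$.
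This curve can be continued as long as it stays in a compact subset of $\Omega$, and $(f\circ\alpha)^+=|\nabla f|^2$ along it.
The point $\alpha(t)$ depends continuously on $(\alpha(0),t)$.
\end{thm}

We also use the \define{first variation inequality}. For a geodesic or a gradient curve $\alpha$, the right derivative of $|q\,\alpha(t)|^2$ is at most $-2\langle\log_{\alpha(t)}q,\alpha^+(t)\rangle$.

\subsection{Packing Numbers and Sudakov's Inequality}

A set is \define{$s$-separated} if any two of its points are at distance at least $s$.
The \define{packing number} $P(A,s)$ is the largest size of an $s$-separated subset of $A$.
The open $s$-balls around a maximal $s$-separated subset of $A$ cover $A$.

\begin{thm}[Sudakov, see {\cite[Theorem 3.18]{ledoux-talagrand}}]\label{thm:sudakov}
There is an absolute constant $c_0>0$ such that every nonempty finite $\e$-separated set $T\subset\R^n$ satisfies
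\[
\bE\max_{v\in T}\langle g,v\rangle\geq c_0\,\e\sqrt{\ln|T|},
\]
where $g$ is a standard Gaussian vector in $\R^n$.
\end{thm}

The left side is called the \define{Gaussian width} of $T$.

\section{Gluing Ranks over a Cover by Balls}\label{sec:gluing}

Fix the field $\F$ and the degree $k$, and put
\[
m=3k+4 .
\]
For $A\subset B\subset X$, let $\rk(A,B)\in\{0,1,\dots,\infty\}$ be the rank of the map $H_{\leq k}(A)\to H_{\leq k}(B)$, where $H_{\leq k}=\bigoplus_{i\leq k}H_i(\,\cdot\,;\F)$.
If $A\subset A'\subset B'\subset B$, then $\rk(A,B)\leq\rk(A',B')$.

\begin{defn}[Content]
The \define{content} of $X$ at the point $x$ and scale $r>0$ is
\[
\cont(x,r)=\sup_{0<R\leq r}\rk\big(B(x,R),\,B(x,R+r/m)\big).
\]
\end{defn}

The following is a variant of Gromov's topological lemma \cite{gromov-betti}.
We keep the nerve fixed while the balls grow. This lets the radii grow arithmetically, and it allows balls of unrelated sizes.

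\begin{lem}[Gluing]\label{lem:gluing}
Let $(a_i,r_i)_{i\in I}$ be a nonempty finite family of points and positive radii.
Let $\cN$ be the nerve of the balls $B(a_i,r_i/m)$, and let $N_s$ be the number of its simplices of dimension at most $s$. Then $N_k\leq|I|^{k+1}$, and
\[
\rk\Big(\bigcup_i B(a_i,r_i/m),\ \bigcup_i B(a_i,r_i)\Big)\leq N_k\cdot\max_i\cont(a_i,r_i).
\]
\end{lem}

\begin{proof}
Every simplex of dimension at most $k$ is the set of entries of a $(k+1)$-tuple, so $N_k\leq |I|^{k+1}$.
Let $c$ be the maximum in the statement, which we may assume is finite, and put $\delta_i=r_i/m$.
For $\sigma\in\cN$ and $t=0,\dots,k+1$, set
\[
U_\sigma^t=\bigcap_{i\in\sigma}B\big(a_i,(3t+1)\delta_i\big).
\]
Choose $i\in\sigma$ with $\delta_i$ smallest. Since $|a_ia_l|<\delta_i+\delta_l$ for all $l\in\sigma$, we have for $t\leq k$
\[
U_\sigma^t\subset B\big(a_i,(3t+1)\delta_i\big)\subset B\big(a_i,(3t+2)\delta_i\big)\subset U_\sigma^{t+1}.
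\]
As $(3t+1)\delta_i\leq r_i$, this gives
\begin{equation}\label{eq:piece}
\rk(U_\sigma^t,U_\sigma^{t+1})\leq c.
\end{equation}

Let $D^t$ be the total complex of the \v{C}ech double complex $\bigoplus_{\sigma\in\cN}\Sing_*(U_\sigma^t)$ of singular chains, in which a $j$-chain on $U^t_\sigma$ has degree $j+\dim\sigma$.
Inclusions give chain maps $D^t\to D^{t+1}$. They commute with the augmentations
\[
D^t\to\Sing_*\Big(\bigcup_iB\big(a_i,(3t+1)\delta_i\big)\Big).
\]
For $t=0$ the augmentation is a quasi-isomorphism, by the Mayer--Vietoris principle for an open cover \cite[\S15]{bott-tu}.
For $t=k+1$ the radii are $m\delta_i=r_i$.
It therefore suffices to bound the rank of $H_{\leq k}(D^0)\to H_{\leq k}(D^{k+1})$.

Let $D_s^t\subset D^t$ be the subcomplex given by the simplices of dimension at most $s$. We claim that
\begin{equation}\label{eq:claim}
H_{\leq k}(D^t_s)\to H_{\leq k}(D_s^{t+s+1})\quad\text{has rank at most } N_s\,c\quad\text{if } t+s\leq k.
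\end{equation}
For $s=0$ this follows from \eqref{eq:piece}. For $s>0$, consider the map
\[
H_{\leq k}(D_s^t)\to H_{\leq k}(D_s^{t+1}/D_{s-1}^{t+1}).
\]
It factors through $H_{\leq k}(D_s^t/D_{s-1}^t)$, so by \eqref{eq:piece} its kernel $W$ has codimension at most $(N_s-N_{s-1})c$.
By exactness, the image of $W$ in $H_{\leq k}(D_s^{t+1})$ comes from $H_{\leq k}(D_{s-1}^{t+1})$.
By induction, the image of $W$ in $H_{\leq k}(D_s^{t+s+1})$ then has dimension at most $N_{s-1}c$.
This proves \eqref{eq:claim}.

Finally, $D_k^0$ contains all elements of $D^0$ of degree at most $k$, so $H_{\leq k}(D^0_k)\to H_{\leq k}(D^0)$ is onto.
Now apply \eqref{eq:claim} with $t=0$ and $s=k$.
\end{proof}

\section{Cores, Entropy and the Upper Bound}\label{sec:upper}

Fix a point $o\in X$, and let $Q$ be the closed ball of radius $1/4$ around $o$.
By \eqref{eq:concave}, for every $q\in Q$ the function $|q\,\cdot|^2$ is $4$-concave on $B(o,1)$.
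This ball contains all minimizing geodesics between points of $Q$.

\subsection{An Asymmetric Distance and its Balls}

\begin{defn}[Cores]
For $x,y\in X$ set
\[
\rho(x,y)=\max_{q\in Q}\big(|qx|^2-|qy|^2\big).
\]
For $x\in Q$ and $t>0$, the \define{core} at $x$ of level $t$ is
\[
K(x,t)=\{y\in Q\mid\rho(x,y)\leq t\}.
\]
\end{defn}

Thus $y$ lies in a core at $x$ when moving from $x$ to $y$ does not bring one much closer to any point of $Q$.
For example, let $X$ be the product of a Euclidean space and a circle of small length $r$, and let $x=o$.
Then $K(x,r^2)$ contains the circle through $x$, but it has width only $O(r^2)$ in the Euclidean directions.

The function $\rho$ is continuous and $\rho(x,x)=0$. For $x,y,z\in Q$ it satisfies
\begin{equation}\label{eq:rho}
\rho(x,z)\leq\rho(x,y)+\rho(y,z)\qquad\text{and}\qquad |xy|^2\leq\rho(x,y),
\end{equation}
where the second inequality comes from taking $q=y$.

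\begin{lem}[Deformation into the Core]\label{lem:deform}
Suppose $B(x,R)\subset Q$. Then the identity of $B(x,R)$ is homotopic, within $B(x,R)$, to a map with image in $K(x,4R^2)$.
\end{lem}

\begin{proof}
The functions $h=-\rho(x,\cdot)$ and $f=\min\{h,-4R^2\}$ are $4$-concave on $B(o,1)$, and $h(x)=0$.
We use the gradient flow of $f$.
Points of $K(x,4R^2)$ are maxima of $f$, so they do not move.

Let $y\in B(x,R)\setminus K(x,4R^2)$. Then $f=h$ near $y$, and \eqref{eq:gradient} applied to $h$ gives
\[
\langle\log_yx,\nabla_yf\rangle\geq\rho(x,y)-2|xy|^2\geq 2R^2 .
\]
By the first variation inequality, the distance to $x$ is nonincreasing along every gradient curve that starts in $B(x,R)$.
Such a curve therefore exists for all time and stays in $B(x,R)$.
The same estimate gives $|\nabla_yf|\geq 2R$.
So $f$ increases at rate at least $4R^2$ until the curve reaches $K(x,4R^2)$.
Since $f$ is bounded on $Q$, all these curves arrive there by a common finite time.
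\end{proof}

\begin{lem}[Cores in a Tangent Space]\label{lem:tangent}
Let $x\in Q$ be regular. For all $q,y\in Q$,
\[
|qy|\leq 2\,|\log_xq-\log_xy|
\qquad\text{and}\qquad
\langle\log_xq,\log_xy\rangle\leq\tfrac32\,\rho(x,y).
\]
\end{lem}

\begin{proof}
Both vectors have length at most $1/2$, and the hyperbolic exponential map is $2$-Lipschitz on the ball of that radius. The first inequality follows from (A2).
For the second, apply the first variation inequality and $4$-concavity along the geodesic from $x$ to $y$:
\[
|qy|^2\leq|qx|^2-2\langle\log_xq,\log_xy\rangle+2|xy|^2 .
\]
The inner product is thus at most $\frac12\rho(x,y)+|xy|^2$, and \eqref{eq:rho} finishes the proof.
\end{proof}

\subsection{One Entropy Budget for All Scales}

\begin{defn}[Entropy]
The \define{entropy} at $x\in Q$ and scale $r>0$ is
\[
E(x,r)=\sup_{s>0}\ \Big(\frac{s}{r}\Big)^2\ln P\big(K(x,9r^2),s\big).
\]
\end{defn}

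If $x'\in K(x,5r^2)$ and $r'\leq r/2$, then $K(x',9r'^2)\subset K(x,9r^2)$ by \eqref{eq:rho}. In that case
\begin{equation}\label{eq:nested}
E(x',r')\leq (r/r')^2\,E(x,r).
\end{equation}

The next proposition is the only place where the dimension enters the local estimate quantitatively.

\begin{prop}[Entropy Budget]\label{prop:budget}
There is an absolute constant $C_0$ such that, for every $z\in Q$ and all positive numbers $t_0,t_1,\dots$ with $t_{j+1}\leq t_j/4$,
\[
\sum_j E(z,t_j)\leq C_0\,n .
\]
In particular, $E(z,t)\leq C_0n$ for every $t>0$.
\end{prop}

\begin{proof}
It suffices to treat finitely many scales $t_0,\dots,t_J$.
For each $j$, take any $s_j>0$ and any nonempty $s_j$-separated set $S_j\subset K(z,9t_j^2)$.
By (A1) there is a regular point $x\in Q$ with $\rho(x,z)\leq 7t_J^2$.
Then $\rho(x,y)\leq 16t_j^2$ for all $y\in S_j$. Put
\[
V_j=\Big\{\frac{\log_xy}{4t_j}\ \Big|\ y\in S_j\Big\}\subset T_x=\R^n .
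\]
By \eqref{eq:rho}, $V_j$ lies in the closed unit ball.
By Lemma \ref{lem:tangent}, it has $|S_j|$ elements and is $s_j/(8t_j)$-separated.
The same lemma shows that for $i<j$, $u\in V_i$ and $v\in V_j$,
\begin{equation}\label{eq:obtuse}
\langle u,v\rangle\leq\frac32\cdot\frac{16t_j^2}{16t_it_j}\leq\frac32\cdot4^{-(j-i)} .
\end{equation}

Fix $g\in\R^n$. Let $v_j$ maximize $\langle g,\cdot\rangle$ on $V_j$, and put $a_j=\max\{0,\langle g,v_j\rangle\}$.
The $a_j$ are nonnegative, so the one-sided bound \eqref{eq:obtuse} is enough to give
\[
\Big|\sum_ja_jv_j\Big|^2\leq\sum_ja_j^2+\frac32\sum_{i\neq j}4^{-|i-j|}\,\frac{a_i^2+a_j^2}{2}\leq2\sum_ja_j^2 .
\]
Consequently
\[
\sum_ja_j^2=\Big\langle g,\sum_ja_jv_j\Big\rangle\leq|g|\,\Big(2\sum_ja_j^2\Big)^{1/2},
\]
so that $\sum_ja_j^2\leq2|g|^2$.

Now let $g$ be a standard Gaussian vector. By Theorem \ref{thm:sudakov} and Jensen's inequality,
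\[
\sum_j c_0^2\Big(\frac{s_j}{8t_j}\Big)^2\ln|S_j|\leq\sum_j(\bE a_j)^2\leq\bE\sum_ja_j^2\leq2n .
\]
The pairs $(s_j,S_j)$ were chosen independently of one another. Taking suprema proves the proposition with $C_0=128/c_0^2$.
\end{proof}

\subsection{Passing to a Smaller Scale}

Put $L=6m$, so that $L\geq24$.

\begin{defn}[Successors]\label{defn:successor}
Let $x\in Q$ and $r>0$. A pair $(x',r')$ is a \define{successor} of $(x,r)$ if $x'\in K(x,5r^2)$, if $r'\in\{r/L,\,r/L^2\}$, and if
\begin{equation}\label{eq:successor}
E(x',r')\leq\tfrac12E(x,r)+2L^4\,E(z,r/L)\qquad\text{for every } z\in K(x',6r'^2).
\end{equation}
\end{defn}

We will apply \eqref{eq:successor} with $z$ the limit of an infinite sequence of successors.
That limit is not known when $x'$ is chosen, which is why the inequality is required for every candidate $z$.

\begin{prop}[One Step]\label{prop:step}
If $B(x,r)\subset Q$, then
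\[
\cont(x,r)\leq\exp\big(m^3L^4E(x,r)\big)\cdot\sup\big\{\cont(x',r')\ \big|\ (x',r')\text{ is a successor of }(x,r)\big\}.
\]
\end{prop}

\begin{proof}
Write $E=E(x,r)$, and put
\[
r_1=r/L,\qquad r_2=r/L^2,\qquad\delta_1=r_1/m,\qquad\delta_2=r_2/m .
\]
Note that $3r_2=\delta_1/2$. The set of points of low entropy is
\[
\Lambda=\{y\in K(x,5r^2)\mid E(y,r_1)\leq E/2\},
\]
and it may be empty. Fix $0<R\leq r$, and let $A=B(x,R)\cap K(x,4r^2)$, which contains $x$. By Lemma \ref{lem:deform},
\begin{equation}\label{eq:reduce}
\rk\big(B(x,R),B(x,R+r/m)\big)\leq\rk\big(A,B(x,R+r/m)\big).
\end{equation}

\emph{The cover.}
Let $S_1$ be a maximal $(\delta_1/2)$-separated subset of $\Lambda\cap B(x,R+\delta_1/2)$.
Let $S_2$ be a maximal $\delta_2$-separated subset of
\[
A'=\{y\in A\mid B(y,\delta_1/2)\cap\Lambda=\varnothing\}.
\]
The balls $B(a,\delta_1)$ with $a\in S_1$ cover $A\setminus A'$, and the balls $B(a,\delta_2)$ with $a\in S_2$ cover $A'$.
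Since $\delta_1/2+r_1\leq r/m$, the enlarged balls $B(a,r_i)$ with $a\in S_i$ all lie in $B(x,R+r/m)$.

The disjoint union $S=S_1\cup S_2$ is a $\delta_2$-separated subset of $K(x,9r^2)$. By the definition of entropy,
\[
\ln|S|\leq(r/\delta_2)^2E=m^2L^4E .
\]
As $k+1\leq m$, Lemma \ref{lem:gluing} bounds the right side of \eqref{eq:reduce} by
\[
\exp(m^3L^4E)\cdot\max\{\cont(a,r_i)\mid i\in\{1,2\},\ a\in S_i\}.
\]

\emph{The members of the cover are successors.}
All the centers lie in $K(x,5r^2)$.
If $a\in S_1$, then $E(a,r_1)\leq E/2$, so \eqref{eq:successor} holds for $(a,r_1)$.

Let $a\in S_2$ and $z\in K(a,6r_2^2)$.
By \eqref{eq:rho} we have $|az|<3r_2=\delta_1/2$, so $z\notin\Lambda$.
On the other hand, $\rho(x,z)\leq4r^2+6r_2^2\leq5r^2$, so $z\in K(x,5r^2)$.
The definition of $\Lambda$ now forces $E(z,r_1)>E/2$.
Together with \eqref{eq:nested}, this gives
\[
E(a,r_2)\leq L^4E\leq2L^4E(z,r_1).
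\]
Hence \eqref{eq:successor} holds for $(a,r_2)$.
Taking the supremum over $R$ completes the proof.
\end{proof}

\begin{rmk}
The factor in Proposition \ref{prop:step} tends to $1$ as the entropy tends to $0$.
For this reason we can pass through infinitely many scales, and we never need to count the scales at which critical points occur.
\end{rmk}

\subsection{The Local and Global Theorems}

\begin{thm}[Local Bound]\label{thm:local}
There is an absolute constant $C_1$ such that, for every $n$-dimensional Alexandrov space $X$ of curvature at least $-1$ and every $o\in X$,
\[
\cont(o,1/20)\leq\exp\big(C_1(k+1)^{11}n\big).
\]
\end{thm}

\begin{proof}
Put $b=\exp(5C_0m^3L^8n)$. Since $L=6m$ and $m\leq4(k+1)$, it suffices to show that $\cont(o,1/20)\leq b$. Suppose that this fails.

\emph{A sequence of successors.}
Start from $(x_0,r_0)=(o,1/20)$. We choose pairs $(x_j,r_j)$, each a successor of the one before, such that
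\begin{equation}\label{eq:chain}
\cont(x_j,r_j)>b\cdot\exp\Big(-m^3L^4\sum_{i<j}E_i\Big),\qquad\text{where } E_i=E(x_i,r_i).
\end{equation}
Each $E_i$ is finite by Proposition \ref{prop:budget}.
Proposition \ref{prop:step} supplies the next pair whenever $B(x_j,r_j)\subset Q$.
To verify this condition, note that in any sequence of successors
\begin{equation}\label{eq:tail}
|x_jx_l|^2\leq\rho(x_j,x_l)\leq5\sum_{j\leq i<l}r_i^2\leq6r_j^2\qquad\text{for } j\leq l .
\end{equation}
In particular $|ox_j|+r_j\leq(\sqrt6+1)/20<1/4$, so the construction never stops.
By \eqref{eq:tail} the centers converge to a point $z\in Q$, and $z\in K(x_j,6r_j^2)$ for every $j$.

\emph{The total cost.}
We may use this one point $z$ in \eqref{eq:successor} at every step:
\[
E_{j+1}\leq\tfrac12E_j+2L^4E(z,r_j/L).
\]
Sum over $j<J$, and apply Proposition \ref{prop:budget} both to $E_0$ and to the scales $r_j/L$ at $z$. This gives
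\[
\sum_{j\leq J}E_j\leq C_0n+\frac12\sum_{j\leq J}E_j+2L^4C_0n .
\]
Hence $\sum_{j\geq 0}E_j\leq5L^4C_0n$.
It follows that $E_j\to0$ and, by \eqref{eq:chain}, that $\cont(x_j,r_j)>1$ for every $j$.

\emph{The content is eventually trivial.}
Put $s_j=r_j/(2m)$.
For large $j$ we have $E_j<(2m)^{-2}\ln2$, so any two points of $K(x_j,9r_j^2)$ are at distance less than $s_j$.
This core contains both $x_j$ and $z$, and therefore
\[
K(x_j,4r_j^2)\subset B(z,s_j)\subset B(x_j,r_j/m).
\]
By Lemma \ref{lem:deform}, for each $R\leq r_j$ the inclusion $B(x_j,R)\subset B(x_j,R+r_j/m)$ is homotopic to a map that factors through $B(z,s_j)$.
By (A4), this ball is contractible for large $j$.
So $\cont(x_j,r_j)\leq1$ for large $j$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(1) Any finite set of classes in $H_{\leq k}(X)$ comes from some ball $B(o,R)$.
Rescaling preserves nonnegative curvature, so we may assume that $R\leq1/20$.
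The classes then span a space of dimension at most $\cont(o,1/20)$, and Theorem \ref{thm:local} applies.

(2) Let $\delta=1/(20m)$, and let $I$ be a maximal $\delta$-separated subset of $X$.
Since $n\geq2$, we have $V(D)\leq e^{(n-1)D}$, and also $V(\delta/2)\geq(\delta/2)^n/n$.
The usual packing argument with (A3) gives
\[
|I|\leq n(40m)^ne^{(n-1)D}.
\]
It also shows that each ball $B(a,\delta)$ with $a\in I$ meets at most $V(9\delta/2)/V(\delta/2)\leq10^n$ of these balls, counting itself.
So their nerve has $N_k\leq10^{nk}|I|$.
These balls cover $X$. Lemma \ref{lem:gluing}, with all radii equal to $1/20$, and Theorem \ref{thm:local} give
\[
\dim H_{\leq k}(X)\leq10^{nk}\cdot n(40m)^ne^{(n-1)D}\cdot\exp\big(C_1(k+1)^{11}n\big).
\]
The factors $10^{nk}$ and $n(40m)^n$ are absorbed by enlarging the constant.
\end{proof}

\section{Sharpness and Consequences}\label{sec:examples}

\subsection{Quotients with Exponentially Large Betti Numbers}

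The lower bound in Theorem \ref{thm:growth} comes from a standard computation in equivariant cohomology, which turns isolated fixed points into low-degree classes of the quotient.
The next proposition and Theorem \ref{thm:main} together prove Theorem \ref{thm:growth}.

\begin{prop}\label{prop:examples}
Suppose that $k\geq3$, or that $k=2$ and $\F$ has characteristic $p>0$.
For every $n\geq k$ there is a compact nonnegatively curved Alexandrov space $X$ of dimension $n$ with $b_k(X;\F)\geq2^{\lfloor(n-k)/2\rfloor}$.
\end{prop}

\begin{proof}
Let $S^1$ act on the product $M=(S^2)^l$ of round spheres by rotating all factors through the same angle.
Let $G$ be either $S^1$ or its subgroup $\Z/p$, and put $d=2$ or $d=1$ respectively, so that $H^d(BG;\F)\cong\F$.
The quotient $Y=M/G$ is a nonnegatively curved Alexandrov space \cite{bgp}.
The fixed set $Z$ has $2^l$ points, and the action is free outside $Z$.
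Thus $H^{d+1}_G(M,Z)\cong H^{d+1}(Y,Z)\cong H^{d+1}(Y)$, and we have an exact sequence
\[
H^d_G(M)\to H^d_G(Z)\to H^{d+1}(Y).
\]
The middle term has dimension $2^l$.
By the Serre spectral sequence, the first term has dimension at most $l+1$ for $G=S^1$, and at most $1$ for $G=\Z/p$. Hence
\[
b_3(M/S^1;\F)\geq2^l-l-1\qquad\text{and}\qquad b_2\big(M/(\Z/p);\F\big)\geq2^l-1 .
\]

For $k\geq3$, take $l=\lfloor(n-k)/2\rfloor+2$, and let $X$ be the product of $M/S^1$ with a flat torus of dimension $n-2l+1\geq k-3$.
The K\"unneth formula gives $b_k(X;\F)\geq2^l-l-1\geq2^{l-2}$.
For $k=2$, take $l=\lfloor n/2\rfloor$, and let $X$ be $M/(\Z/p)$, multiplied by a circle if $n$ is odd.
Then $b_2(X;\F)\geq 2^{l-1}$.
\end{proof}

\subsection{Closed Manifolds}

\begin{cor}\label{cor:manifolds}
There is an absolute constant $C'$ such that, for every closed connected $n$-manifold $M$ of nonnegative sectional curvature with $n\geq 2$ and every $k\geq1$, each of the following is at most $\exp(C'k^{11}n)$:
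\begin{enumerate}
\item the least number of generators of $H_k(M;\Z)$;
\item the Betti number $b_{n-k}(M;\F)$, for any field $\F$;
\item the rank of $\pi_k(M)$, if $M$ is simply connected.
\end{enumerate}
\end{cor}

\begin{proof}
The least number of generators is $\max_p\dim(H_k(M;\Z)\otimes\F_p)\leq\max_pb_k(M;\F_p)$, so (1) follows from Theorem \ref{thm:main}.

For (2), use Poincar\'e duality if $M$ is orientable over $\F$.
Otherwise the characteristic is not $2$, and the transfer shows that the Betti numbers of $M$ are at most those of its orientation cover.

For (3), we may assume $k\geq 2$. The group $\pi_k(M)\otimes\mathbb{Q}$ embeds in $H_{k-1}(\Omega M;\mathbb{Q})$.
The rational loop space homology is computed by a tensor algebra with $b_{d+1}(M;\mathbb{Q})$ generators in each degree $d\geq1$; see \cite{fht}.
The rank is therefore at most $\sum\prod_ib_{d_i+1}(M;\mathbb{Q})$, summed over the $2^{k-2}$ compositions $d_1+\dots+d_s=k-1$.
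Since $\sum_i(d_i+2)^{11}\leq(3k)^{11}$, Theorem \ref{thm:main} bounds each product by $\exp(C(3k)^{11}n)$.
\end{proof}

\section{Discussion and Future Work}\label{sec:future}

A collapsed space can have topology at a number of scales proportional to its dimension.
We have shown that, in each fixed degree, all of these scales together cost only a singly exponential factor, and that for Alexandrov spaces such a factor is needed from degree three on.
Three questions remain.

\begin{enumerate}
\item Is the total Betti number of a nonnegatively curved $n$-manifold at most $2^{O(n)}$?
Proposition \ref{prop:budget} does not involve $k$.
The degree enters through Lemma \ref{lem:gluing}, which needs $k+1$ successive enlargements and counts the whole $k$-skeleton of a nerve.
We have not optimized the exponent $11$, but removing the dependence on $k$ would require another way of gluing.

\item Is $b_k$ bounded by a polynomial in $n$ for nonnegatively curved \emph{manifolds}, as it is for tori?
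Our proof applies to the singular spaces of Proposition \ref{prop:examples}, so a positive answer must use a property that those spaces lack.

\item How fast does $\beta_2(n;\mathbb{Q})$ grow?
Theorem \ref{thm:main} gives an exponential upper bound, but our examples in degree two require positive characteristic.
\end{enumerate}

\end{document}
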